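\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks

\newtheorem{teo}{Theorem}
\newtheorem{lema}{Lemma}
\newtheorem{propo}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Circular partial Fourier integrals]
{Circular partial Fourier integrals beyond the Rademacher--Menshov bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42B25 (primary), 42B08, 42B15 (secondary)}
\keywords{Disc multiplier, maximal operator, almost everywhere convergence,
lacunary set, Bochner--Riesz means}

\begin{abstract}
We prove that the maximal operator of disc multipliers in the plane is of weak
type $(2,2)$ when the radii tend doubly exponentially to a positive limit. For $N$
radii approaching the limit geometrically, its weak type norm is
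$O((\log N)^{1/2}\log\log N)$. Consequently, the circular partial Fourier
integrals of every $L^2$ function converge almost everywhere along certain sets of
radii that are not finite unions of lacunary sequences. Along lacunary sets of any
finite order, the weight $(\log\log)^{1+\varepsilon}$ suffices in place of the weight
$(\log\log)^2$ of Carbery, Gorges, Marletta and Thiele.
\end{abstract}

\maketitle

\section{Introduction}

Carleson \cite{Ca} confirmed Lusin's conjecture that the Fourier expansion of a
square integrable function of one variable converges almost everywhere. The same
question for the circular partial integrals
$$
S_Rf(x)=\frac{1}{(2\pi)^2}\int_{|\xi|<R}\widehat f(\xi)e^{ix\cdot\xi}\,d\xi,
\qquad f\in L^2(\R^2),
$$
is a long-standing open problem.

Convergence is classical when $R\to\infty$ through a lacunary sequence, see for
instance \cite{CRV}. For unrestricted $R$ it holds if $|\widehat f\,|^2$ is
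integrable against $\log^2(2+|\xi|)$, see Carbery and Soria \cite{CS}. The first
intermediate case is that of a second order lacunary set, such as
$\{2^k+2^j:j<k\}$. Here Carbery, Gorges, Marletta and Thiele \cite{CGMT} proved
convergence, in every dimension, provided that
\begin{equation}\label{cgmt}
\int|\widehat f(\xi)|^2\big(\log\log(8+|\xi|)\big)^2d\xi<\infty .
\end{equation}
The difficulty comes from radii that accumulate at a positive number. For $N$ such
radii the Rademacher--Menshov inequality bounds the maximal operator by $C\log N$,
and this leads to \eqref{cgmt}. By Menshov's examples (see \cite{KS}),
orthogonality alone gives nothing better. As far as we know, no better estimate was
available for the radii $1-2^{-j}$, and a weak type $(2,2)$ inequality was not known
for any infinite set of radii with a positive accumulation point.

The purpose of this paper is to pass this barrier in the plane. We prove the weak
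type $(2,2)$ inequality for radii such as $1\pm2^{-2^j}$. It follows that Lusin's
conjecture holds, for all $f\in L^2(\R^2)$, along certain sets of radii that are
not finite unions of lacunary sequences. For the radii $1\pm2^{-j}$, $j\le N$, we
replace $\log N$ by $(\log N)^{1/2}\log\log N$. This lowers the exponent $2$ in
\eqref{cgmt} to $1+\varepsilon$, for lacunary sets of any finite order. We do not
know whether the weight can be removed altogether for such sets, and our arguments
are restricted to two dimensions.

The idea is to reveal the point $x$ gradually, by a random walk whose steps become
shorter and shorter. A function with spectrum within distance $\beta$ of the unit
circle is rarely large where its square function is small. The size of that square
function is known as soon as $x$ is known up to an error $\beta^{-1/2}$. Thus large
values of a block of the expansion can be detected early, and stopping time
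arguments become available.

Several ingredients have classical origins. The square function estimate is a
localized form of the $L^4$ argument of Fefferman \cite{F} and C\'ordoba \cite{Co};
for related superlevel set estimates see \cite{FGM}. The chaining in Section
\ref{sec:double} adapts the criterion of Chentsov \cite{Ch}, see also
\cite[Section 10]{B}. Section \ref{sec:lac} uses the Bellman function approach to
the Carleson embedding theorem \cite{NT}. That theorem fails for general
operator-valued measures \cite{NTV}, but our operators almost commute.

Section \ref{sec:prel} contains the statements, Theorems
\ref{tdouble}--\ref{tBR}, and the construction of the random walk. The square
function is studied in Section \ref{sec:sq}. The two maximal inequalities are
proved in Sections \ref{sec:double} and \ref{sec:lac}, and their consequences in
Section \ref{sec:conv}.

\section{Preliminaries and statement of results}\label{sec:prel}

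Write $\|g\|_{2,\infty}=\sup_{\lambda>0}\lambda|\{|g|>\lambda\}|^{1/2}$. In the
next two theorems either sign may be chosen. By scaling, the radii may be multiplied
by any $r>0$.

\begin{teo}\label{tdouble}
Let $\gamma>1$, $0<\delta_1\le1/2$ and $0<\delta_{j+1}\le\delta_j^\gamma$ for
$j\ge1$. Then
$$
\Big\|\sup_{j\ge1}|S_{1\pm\delta_j}f|\Big\|_{2,\infty}\le C_\gamma\|f\|_2,
\qquad f\in L^2(\R^2).
$$
\end{teo}

\begin{teo}\label{tlac}
Let $N\ge16$, $0<\delta_1\le1$ and $0<\delta_{j+1}\le\delta_j/2$ for $j<N$. Then
$$
\Big\|\max_{j\le N}|S_{1\pm\delta_j}f|\Big\|_{2,\infty}
\le C(\log N)^{1/2}(\log\log N)\|f\|_2,\qquad f\in L^2(\R^2).
$$
\end{teo}

We use the following version of lacunarity of finite order, cf.\ \cite{SS}.
A set $E$ has \emph{depth} $0$ in $[a,b]$ if it does not meet $(a,b)$. It has depth
at most $m+1$ in $[a,b]$ if there are $r\in[a,b]$ and positive numbers $\delta_j$,
with $\delta_1\le1$ and $\delta_{j+1}\le\delta_j/2$, such that $E$ has depth at
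most $m$ in the closure of each component of
$$
(a,b)\setminus\{r,\ r(1+\delta_j),\ r(1-\delta_j):j\ge1\}.
$$
A set $E\subset[1,\infty)$ is \emph{lacunary of order} $m+1$ if it has depth at
most $m$ in every $[2^k,2^{k+1}]$. We call it \emph{strongly lacunary} of that
order if all the sequences can be chosen with $\delta_1\le1/2$ and
$\delta_{j+1}\le\delta_j^2$.

For example, $\{2^k+2^j:0\le j<k\}$ is lacunary of order $2$. The set
$\{2^k+2^{k-2^j}:1\le2^j\le k\}$ is strongly lacunary of order $2$. It has about
$\log_2k$ points in $[2^k,2^{k+1}]$, so it is not a finite union of lacunary
sequences.

\begin{teo}\label{tconv}
Let $f\in L^2(\R^2)$. Then $S_Rf\to f$ almost everywhere as $R\to\infty$ in $E$,
in each of the following cases:
\begin{itemize}
\item[(a)] $E$ is strongly lacunary of finite order;
\item[(b)] $E$ is lacunary of finite order and
$$
\int_{|\xi|>100}|\widehat f(\xi)|^2(\log\log|\xi|)(\log\log\log|\xi|)^2\,d\xi<\infty.
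$$
\end{itemize}
\end{teo}

Theorem \ref{tdouble} also controls the Bochner--Riesz means simultaneously for all
small orders. Let $S^s$ be the operator with multiplier $(1-|\xi|^2)_+^s$.

\begin{teo}\label{tBR}
The operator $f\mapsto\sup_{0<s\le1}|S^sf|$ is of weak type $(2,2)$ on $\R^2$.
\end{teo}

We now fix the setting of the proofs. The \emph{spectrum} of a function is the
support of its Fourier transform. A \emph{layered family} consists of nonzero
functions $d_1,\dots,d_M\in L^2(\R^2)$ and numbers
$$
0<\alpha_1\le\beta_1<\alpha_2\le\beta_2<\dots<\alpha_M\le\beta_M\le1/100,
$$
such that $d_k$ has spectrum in $\{\alpha_k\le||\xi|-1|\le\beta_k\}$. The $d_k$ are
bounded, continuous and orthogonal. For $I\subset\{1,\dots,M\}$ put
$$
F_I=\sum_{k\in I}d_k,\qquad F=F_{[1,M]},\qquad F^*=\max_{m\le M}|F_{[1,m]}|.
$$

Fix a probability density $\varphi$ on $\R^2$, with spectrum in the unit disc, such
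that $\varphi(x)\approx(1+|x|^2)^{-2}$. One may take a multiple of
$(1+|\cdot|^2)^{-2}*|\psi|^2$, where $\psi\ne0$ is a Schwartz function with spectrum
in $\{|\xi|\le1/2\}$. Given $\rho_1,\dots,\rho_M>0$, put
$\varphi_k(y)=\rho_k^2\varphi(\rho_ky)$ and equip $\Omega=(\R^2)^{M+1}$ with the
measure
$$
d\mu=dx_0\prod_{k=1}^M\varphi_k(y_k)\,dy_k .
$$
Let $x_k=x_0+y_1+\dots+y_k$ and $X=x_M$. Let $\mathcal F_k$ be the
$\sigma$-algebra generated by $x_0,\dots,x_k$. The conditional expectation $E_k$
with respect to $\mathcal F_k$ is integration in $y_{k+1},\dots,y_M$. Finally, set
$$
\Omega_0=\{|X-x_k|\le\beta_k^{-1/2}\ \text{for all } 1\le k\le M\}.
$$

\begin{lema}\label{walk}
There is an absolute $c_0>0$ such that the following holds whenever
\begin{equation}\label{steps}
\rho_{k+1}\ge2\rho_k\quad(k<M),\qquad\sum_{k<M}\beta_k^{1/2}\rho_{k+1}^{-1}\le c_0 .
\end{equation}
\begin{itemize}
\item[(a)] Each $x_k$ is distributed according to Lebesgue measure. The event
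$\Omega_0$ depends only on the steps $y_k$ and has probability at least $1/2$.
Moreover $\mu(\Omega_0\cap\{X\in A\})\ge|A|/2$ for measurable $A\subset\R^2$.
\item[(b)] If $g\in L^1$ and $\widehat g=0$ on $\{|\xi|\le\rho_k\}$, then
$E_{k-1}\,g(X)=0$.
\item[(c)] Let $0\le h\le1$ be $\mathcal F_{k-1}$-measurable, and let $h^\flat(x)$
be its average over the steps given $X=x$. Then $h^\flat$ has spectrum in
$\{|\xi|\le\rho_k\}$, and $\int h\,g(X)\,d\mu=\int h^\flat g\,dx$ for $g\in L^1$.
\end{itemize}
\end{lema}

\begin{proof}
The measure $\mu$ keeps its form if the coordinate $x_0$ is replaced by any $x_k$.
The mean of $|X-x_k|$ is at most $C/\rho_{k+1}$, so (a) follows from Markov's
inequality. For (b), integrate first in $y_k$. For (c), write $h$ as a function of
$x_{k-1},y_1,\dots,y_{k-1}$, and let $h_0(x_{k-1})$ be its average over these steps.
Then $h^\flat=h_0*\varphi_k*\dots*\varphi_M$.
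\end{proof}

We shall also use the pointwise inequality behind the Rademacher--Menshov theorem.
For $n=2^r$, the binary expansion of $i$ gives
\begin{equation}\label{RM}
\max_{i\le n}|u_1+\dots+u_i|\le\sum_{s=0}^r
\bigg(\sum_{j\le2^{r-s}}\Big|\sum_{(j-1)2^s<i\le j2^s}u_i\Big|^2\bigg)^{1/2}.
\end{equation}
The constants in $\lesssim$, $\approx$ and $O(\cdot)$ are absolute unless a
dependence is indicated.

\section{The square function of a thin annulus}\label{sec:sq}

The point of the next lemma is that its constants do not depend on $\beta$.

\begin{lema}\label{cordoba}
Let $0<\beta\le1/100$, and let $H\in L^2(\R^2)$ have spectrum in
$\{||\xi|-1|\le\beta\}$. There is a function $G=G[H,\beta]\ge0$ with the following
properties. For every $\eta>0$ and every weight $w(x)=(1+\rho^2|x-z|^2)^{-2}$ with
$z\in\R^2$ and $0\le\rho\le\beta$,
\begin{itemize}
\item[(a)] $G(x)\lesssim G(x')$ if $|x-x'|\le\beta^{-1/2}$;
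\item[(b)] $\int Gw\lesssim\int|H|^2w$;
\item[(c)] $\int_{\{G\le\eta\}}|H|^4w\lesssim\eta\int|H|^2w$.
\end{itemize}
\end{lema}

\begin{proof}
Put $\sigma=\beta^{1/2}$, $\nu(\theta)=(\cos\theta,\sin\theta)$ and
$\nu_k=\nu(k\sigma)$ for $0\le k<2\pi/\sigma$. Decompose $\widehat H$ by a partition
of unity $\psi(\xi/\sigma-n)$, $n\in\mathbb Z^2$, with $\psi\in C_c^\infty$. Assign
each nonzero piece to a point $\nu_k$ nearest to $\sigma n$. This gives
$H=\sum_kH_k$, where $H_k$ consists of $O(1)$ pieces, and
$u_k=e^{-ix\cdot\nu_k}H_k$ has spectrum in
$$
\{|\xi\cdot\nu_k^\perp|\le C\sigma,\ |\xi\cdot\nu_k|\le C\sigma^2\}.
$$
The values of the pieces at $x$ are, up to a constant factor, the Fourier
coefficients of the periodization of $y\mapsto H(x-y)\check\psi(\sigma y)$.
Parseval's identity and the Cauchy--Schwarz inequality therefore give
\begin{equation}\label{bessel}
\sum_k|H_k(x)|^2\lesssim\int|H(x-y)|^2\frac{\sigma^2\,dy}{(1+\sigma|y|)^8}.
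\end{equation}
Define
$$
|y|_k^2=\sigma^2(y\cdot\nu_k^\perp)^2+\sigma^4(y\cdot\nu_k)^2,\qquad
W_k(y)=\sigma^3(1+|y|_k^2)^{-4},
$$
and set $g_k=|H_k|^2*W_k$, $G=\sum_kg_k$. Since $|y|_k\le\sigma|y|$, (a) holds.
Next, $w(x+y)\lesssim(1+\rho|y|)^4w(x)$ and $\rho|y|\le|y|_k$. Hence
$w*W_k\lesssim w$, and likewise for the kernel in \eqref{bessel}. This proves (b).

To prove (c), split the indices into eight groups according to the interval
$[i\pi/4,(i+1)\pi/4)$ containing $k\sigma$. It suffices to treat the sum
$\widetilde H$ of the $H_k$ in one group. Let $\zeta$ be a smooth function equal to
$1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a pair $p=(k,k')$ in the
group, with $k\le k'$, put
\begin{align*}
G_p&=g_k+g_{k+1}+\dots+g_{k'},&\omega_p&=\nu_k+\nu_{k'},\\
a_p&=w^{1/2}\zeta(G_p/\eta)u_ku_{k'},&m_p&=(wg_kg_{k'})^{1/2}\one_{\{G_p\le2\eta\}}.
\end{align*}
On $\{G\le\eta\}$ we have
\begin{equation}\label{square}
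w^{1/2}\widetilde H^2=\sum_pc_pa_pe^{ix\cdot\omega_p},\qquad c_p\in\{1,2\}.
\end{equation}

We show that the terms on the right are almost orthogonal on $\R^2$. If
$|h|_j\le2$, the derivatives along the vector $h$ satisfy
$|\partial_h^iu_j|\lesssim g_j^{1/2}$ and $|\partial_h^ig_j|\lesssim g_j$ for
$i\le3$. The first bound comes from the reproducing formula for $u_j$, and the second
from differentiating $W_j$. Also $\rho|h|\le2$, so
$|\partial_h^iw^{1/2}|\lesssim w^{1/2}$. Call $h$ \emph{admissible} for $p$ if
$|h|_j\le2$ for all $k\le j\le k'$. Then $|\partial_h^ia_p|\lesssim m_p$ for
$i\le3$.

We claim that for any two pairs $p=(k,k')$ and $q=(l,l')$ there is a vector $h$,
admissible for both, such that
\begin{equation}\label{phase}
|h\cdot(\omega_p-\omega_q)|\gtrsim|p-q|.
\end{equation}
Let $n=k'-k$, $n'=l'-l$ and $D=|k+k'-l-l'|$. We may assume $n\ge n'$, so that
$|p-q|\approx D+n-n'$. Note that $\omega_p=2\cos(n\sigma/2)\nu(\theta)$, where
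$\theta=(k+k')\sigma/2$.

\noindent\textit{Case 1}: $D\ge(n-n')/2$. The vectors $\omega_p,\omega_q$ have
length at least $1$ and make an angle $D\sigma/2\le\pi/4$. So we may take $h$ of
length $1/\sigma$ parallel to $\omega_p-\omega_q$.

\noindent\textit{Case 2}: $D<(n-n')/2$. Take $h=\nu(\theta)/(n\sigma^2)$. It is
admissible, because $|j\sigma-\theta|\le n\sigma/2$ for all
$j\in[k,k']\cup[l,l']$. Moreover,
\begin{align*}
\tfrac12(\omega_q-\omega_p)\cdot\nu(\theta)
&=\cos\frac{n'\sigma}2\cos\frac{D\sigma}2-\cos\frac{n\sigma}2\\
&\ge\cos\frac{(n'+D)\sigma}2-\cos\frac{n\sigma}2\gtrsim\sigma^2n(n-n').
\end{align*}
This proves \eqref{phase}.

Three integrations by parts along $h$ now yield
$$
\Big|\int a_p\overline{a_q}\,e^{ix\cdot(\omega_p-\omega_q)}dx\Big|
\lesssim(1+|p-q|)^{-3}\|m_p\|_2\|m_q\|_2 .
$$
By \eqref{square} and Schur's test,
$\int_{\{G\le\eta\}}|\widetilde H|^4w\lesssim\sum_p\|m_p\|_2^2$. For each fixed $k$
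we have, pointwise,
$$
\sum_{k'\ge k}g_{k'}\one_{\{g_k+\dots+g_{k'}\le2\eta\}}\le2\eta .
$$
Thus $\sum_p\|m_p\|_2^2\le2\eta\int Gw$, and (c) follows from (b).
\end{proof}

\section{Doubly exponential radii}\label{sec:double}

Here we prove Theorem \ref{tdouble}. Consider a layered family with
\begin{equation}\label{gap1}
\beta_k\le\alpha_{k+1}^4\quad(k<M),\qquad\beta_M\le c_0/8,
\end{equation}
and take $\rho_k=\alpha_k/4$. Then \eqref{steps} holds. Put $Z_k=d_k(X)$ and
$a_k=E_{k-1}|Z_k|^2>0$.

For $j<k$ the spectra of $d_j$ and $d_k$ are at distance at least $\alpha_k/2$.
Hence $E_{k-1}(Z_k\overline{Z_j})=0$ by Lemma \ref{walk}(b). Consequently, if
$I\subset(m,M]$ is a random set such that $\{k\in I\}\in\mathcal F_{k-1}$ for all
$k$, then
\begin{equation}\label{orth}
E_m\Big|\sum_{k\in I}Z_k\Big|^2=E_m\sum_{k\in I}|Z_k|^2=E_m\sum_{k\in I}a_k .
\end{equation}
The $Z_k$ are not martingale differences, since all of them depend on the final
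point $X$. The next lemma makes up for this.

\begin{lema}\label{twoblock}
Let $1\le m\le M$, let $I\subset[1,m]$ be an $\mathcal F_{m-1}$-measurable random
set, and put $U=F_I(X)$. Let $\mathcal H$ be an event with
$E_m\one_{\mathcal H}\le s$, where $s>0$ is a constant. Then, for $t>0$,
$$
\mu\big(\Omega_0\cap\{|U|>t\}\cap\mathcal H\big)\lesssim s^{1/2}t^{-2}\int|U|^2d\mu .
$$
\end{lema}

\begin{proof}
Fix $x_0,\dots,x_{m-1}$, and hence $I$. Let $G=G[F_I,\beta_m]$, and set
$$
w(x)=(1+\rho_m^2|x-x_{m-1}|^2)^{-2},\qquad\mathcal J=\rho_m^2\int|F_I|^2w .
$$
The variable $Y=X-x_m$ is independent of $y_m$. With probability at least $1/2$ it
satisfies $|Y|\le\beta_m^{-1/2}\le1/\rho_m$. Given any such value of $Y$, the
density of $X$ is comparable to $\rho_m^2w$. In particular,
$\mathcal J\lesssim E_{m-1}|U|^2$.

On $\Omega_0$ we have $G(X)\lesssim G(x_m)$. So Lemma \ref{cordoba}(c) shows that the
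conditional probability of $\Omega_0\cap\{|U|>t,\ G(x_m)\le\eta\}$ is
$\lesssim\eta t^{-4}\mathcal J$. On the other hand, $G(x_m)$ is
$\mathcal F_m$-measurable, and $E_{m-1}G(x_m)\lesssim\mathcal J$ by Lemma
\ref{cordoba}(b). So the conditional probability of
$\{G(x_m)>\eta\}\cap\mathcal H$ is $\lesssim s\eta^{-1}\mathcal J$. Choose
$\eta=s^{1/2}t^2$ and integrate.
\end{proof}

\begin{propo}\label{pdouble}
If a layered family satisfies \eqref{gap1}, then
$\|F^*\|_{2,\infty}\lesssim\|F\|_2$.
\end{propo}

\begin{proof}
Put $A_0=0$ and $A_k=a_1+\dots+a_k$, so that $\int A_M\,d\mu=\|F\|_2^2$. For a
closed dyadic interval $J\subset[0,1]$, with left half $J'$ and right half $J''$,
let
$$
I(J)=\{k:[A_{k-1},A_k]\subset J\},\qquad U_J=\sum_{k\in I(J)}Z_k .
$$
Note that $\{k\in I(J)\}\in\mathcal F_{k-1}$. Set $t_n=2^{-n/8}$. Call an interval
$J$ of length $2^{-n}$ \emph{bad} if one of the following holds:
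\begin{itemize}
\item[(A)] $|U_{J'}|>t_n$ and $|U_{J''}|>t_n$;
\item[(B)] $|Z_k|>t_n$ for two different $k\in I(J)$.
\end{itemize}

We estimate these events by Lemma \ref{twoblock}, with $t=t_n$ and
$s=2^{-n}t_n^{-2}$, so that $s^{1/2}t^{-2}=2^{-n/8}$. Let $c$ be the midpoint of
$J$. If (A) holds, there is a unique $m$ with $A_{m-1}<c\le A_m$. On this
$\mathcal F_{m-1}$-measurable event, $I(J')\subset[1,m]$ and
$I(J'')\subset(m,M]$. Take $I=I(J')$ on this event and $I=\emptyset$ elsewhere, and
let
$$
\mathcal H=\Big\{\Big|\sum_{k>m,\ k\in I(J'')}Z_k\Big|>t_n\Big\}.
$$
For (B), take $I=\{m\}\cap I(J)$, and let $\mathcal H$ be the event that
$|Z_k|>t_n$ for some $k>m$ in $I(J)$. In both cases $E_m\one_{\mathcal H}\le s$ by
\eqref{orth}. Summing over $m$ and using \eqref{orth} again, we get
$$
\mu(\Omega_0\cap\{J\text{ is bad}\})\lesssim2^{-n/8}\int\sum_{k\in I(J)}a_k\,d\mu .
$$
The sum of the right side over all $J$ is $\lesssim\|F\|_2^2$. Thus, after
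removing from $\Omega_0$ a set of measure $\lesssim\|F\|_2^2$, we may assume that no
interval is bad, that $A_M\le1$, and that $\max_k|Z_k|\le1$. We shall show that then
$F^*(X)\le C$. By Lemma \ref{walk}(a) and homogeneity, this proves the proposition.

Let $T_r=\sum_{n\ge r}t_n$. Suppose that $J_r\supset J_{r+1}\supset\cdots$ with
$|J_n|=2^{-n}$, and that distinct indices $k_n\in I(J_n)$ are given for some values
of $n\ge r$. Then
\begin{equation}\label{chain}
\sum_n|Z_{k_n}|\le\max_n|Z_{k_n}|+T_r .
\end{equation}
Indeed, let $n$ be the smallest of these values. Since (B) fails for $J_n$, either
$|Z_{k_n}|\le t_n$ or the maximum of the remaining terms is at most $t_n$. So
\eqref{chain} follows by induction on the number of terms.

The set $I(J)$ is the union of $I(J')$, $I(J'')$ and at most one further index,
which we call \emph{central} for $J$. Every index is central for exactly one $J$.
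Put $Z_J^*=\max_{k\in I(J)}|Z_k|$, with value $0$ if $I(J)=\emptyset$. Starting from
$J$, pass repeatedly to the half with the larger value of $|U|$. Since (A) fails,
the half discarded from an interval of length $2^{-n}$ contributes at most $t_n$.
The central terms are summed by \eqref{chain}, and $I(\cdot)$ is eventually empty.
Hence
\begin{equation}\label{UJ}
|U_J|\le Z_J^*+2T_r,\qquad|J|=2^{-r}.
\end{equation}

Finally, let $k$ be central for $J_q$, and let
$[0,1]=J_0\supset\dots\supset J_q$ be its dyadic ancestors. Consider those $n$ for
which $n=q$ or $J_{n+1}=J_n''$. The interval $[1,k]$ is the disjoint union of the
corresponding sets $I(J_n')$ and central indices of $J_n$. Apply \eqref{UJ} to each
$J_n'$. Then apply \eqref{chain} once to the central terms and once to the terms
realizing $Z^*_{J_n'}$. We obtain
$$
|F_{[1,k]}(X)|\le2(1+T_0)+2\sum_{n\ge1}T_n\le C.\qedhere
$$
\end{proof}

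\subsection*{Proof of Theorem \ref{tdouble}}
By monotone convergence it is enough to consider finitely many radii. Choose an
integer $q$ with $\gamma^{q-1}\ge4$. The function
$f_j=S_{1\pm\delta_j}f-S_{1\pm\delta_{j+1}}f$ has spectrum in
$\{\delta_{j+1}\le||\xi|-1|\le\delta_j\}$, and
$\delta_{j+q}\le\delta_{j+1}^4$. Set aside the first $O_\gamma(1)$ of the $f_j$, each
of which has norm at most $\|f\|_2$, and discard those that vanish. Split the others
according to $j$ modulo $q$. Each class, listed in order of decreasing $j$, is a
layered family satisfying \eqref{gap1}. If $\delta_n$ is the last distance, then
$S_{1\pm\delta_j}f=S_{1\pm\delta_n}f+\sum_{j\le i<n}f_i$. The theorem now follows
from Proposition \ref{pdouble}. \qed

\section{Lacunary radii}\label{sec:lac}

When the gaps between the layers are short, the steps of the walk must be much
shorter than $1/\alpha_k$, and \eqref{orth} is lost. We shall replace it by Lemma
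\ref{stopped}, which needs two operator estimates. Let $U_t$ be the unitary operator
on $L^2(\R^2)$ with multiplier $e^{it(|\xi|^2-1)}$.

\begin{lema}\label{comm}
Let $|\chi|\le1$, and let $\chi$ have spectrum in $\{|\xi|\le\rho\}$. Regard $\chi$
as a multiplication operator. If $|t|\rho^2\le1/2$, then
$\|[U_t\chi U_{-t},\chi]\|\lesssim|t|\rho^2$.
\end{lema}

\begin{proof}
Let $t\ne0$, $D=-i\nabla$, and let $V$ be multiplication by $e^{i|x|^2/4t}$. Then
$U_t\chi U_{-t}=V^{-1}\chi(2tD)V$. Indeed, for $\chi=e^{i\eta\cdot x}$ both sides
send $f$ to $e^{i\eta\cdot x+it|\eta|^2}f(x+2t\eta)$, and the general case follows
by weak$^*$ density. Since $V$ commutes with $\chi$, a dilation reduces matters to
the commutator $[a(hD),a]$, where $a=\chi(\cdot/\rho)$ and $h=2t\rho^2$.

By Bernstein's inequality all derivatives of $a$ are bounded by absolute constants.
The kernel of $a(hD)$ is supported in $\{|x|\le1\}$. If $f$ is supported in a unit
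square, then $[a(hD),a]f$ is supported within distance $1$ of that square. It does
not change if the multiplication by $a$ is replaced by multiplication by $a\psi$,
where $\psi$ is a standard cutoff equal to $1$ within distance $2$ of the square. Now
$$
\int|\widehat{a\psi}(\eta)||\eta|\,d\eta\lesssim1,\qquad
\|[a(hD),e^{i\eta\cdot x}]\|\le|h||\eta|\,\|\nabla a\|_\infty .
$$
This gives the bound $C|h|$ on each square, and bounded overlap finishes the proof.
\end{proof}

Put $\Lambda=\log(1+2N)$ and
$$
\Psi(p)=p\log\Big(1+\frac1p\Big)=\int_0^1\Big(1-\frac{u}{p+u}\Big)du .
$$
The integral shows that $\Psi$ is operator monotone. On $[1/(2N),3]$ we have
$$
0\le\Psi(p)\le\Lambda p,\qquad0\le\Psi'(p)\le\Lambda,\qquad
-\Psi''(p)=\frac1{p(1+p)^2}\ge\frac1{16p}.
$$

\begin{lema}\label{calc}
There is an absolute constant $B_0>0$ with the following property. Let $P,Q$ be
self-adjoint operators with spectra in $[1/N,2]$ and $\|[P,Q]\|\le N^{-B_0}$. Then
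there is an operator $\mathcal A=\mathcal A(P,Q)$ such that, for all vectors $g,e$ of
norm at most $2$,
\begin{equation}\label{calc1}
\big\langle\big(\Psi(Q)+(P-Q)\Psi'(Q)-\Psi(P)\big)g,g\big\rangle
=\|\mathcal Ag\|^2+O(N^{-2}),
\end{equation}
\begin{multline}\label{calc2}
|\langle(P-Q)g,e\rangle|+\Lambda^{-1}|\langle(\Psi(P)-\Psi(Q))g,e\rangle|\\
\lesssim\|\mathcal Ag\|\big(\langle(P+Q)e,e\rangle+N^{-2}\big)^{1/2}+N^{-2}.
\end{multline}
\end{lema}

\begin{proof}
Let $\zeta$ be a cutoff equal to $1$ on $[1/N,2]$, supported in $[1/(2N),3]$, with
$|\zeta^{(j)}|\le C_jN^j$. For a real smooth function $f$ on $[1/(2N),3]^2$, let
$\widetilde f(p,q)=\zeta(p)f(p,q)\zeta(q)$, and define
$$
f(P,Q)=\frac1{(2\pi)^2}\iint\widehat{\widetilde f}(s,t)\,e^{isP}e^{itQ}\,ds\,dt .
$$
Multiplying $f$ by a function of $p$, or of $q$, multiplies $f(P,Q)$ by that function
of $P$ on the left, or of $Q$ on the right. Moreover
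$\|[e^{isP},e^{itQ}]\|\le|st|\,\|[P,Q]\|$. It follows that
\begin{equation}\label{hom}
\|f_1(P,Q)^*f_2(P,Q)-(f_1f_2)(P,Q)\|
\lesssim\|\widetilde f_1\|_{C^5}\|\widetilde f_2\|_{C^5}\|[P,Q]\| .
\end{equation}
Set
$$
\kappa(p,q)=-\int_0^1(1-s)\Psi''(q+s(p-q))\,ds\ge\frac1{32(p+q)},
\qquad a=(p-q)\kappa^{1/2}.
$$
Then $a^2=\Psi(q)+(p-q)\Psi'(q)-\Psi(p)$. For $\phi(p)=p$, and also for
$\phi=\Psi/\Lambda$, put
$$
b=\kappa^{-1/2}\,\frac{\phi(p)-\phi(q)}{p-q},\qquad c=\big(33(p+q)-b^2\big)^{1/2}.
$$
Since $|\phi'|\le1$, we have $c^2\ge p+q\ge1/N$. So $a,b,c$ are smooth, and their
$C^5$ norms are bounded by a fixed power of $N$. If $B_0$ is large, the error in
\eqref{hom} is $O(N^{-2})$ for these functions.

Take $\mathcal A=a(P,Q)$. Then \eqref{hom} gives \eqref{calc1}. It also gives
\begin{gather*}
\phi(P)-\phi(Q)=b(P,Q)^*\mathcal A+O(N^{-2}),\\
\|b(P,Q)e\|^2+\|c(P,Q)e\|^2=33\langle(P+Q)e,e\rangle+O(N^{-2}),
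\end{gather*}
and these imply \eqref{calc2}.
\end{proof}

Let $B=B_0+2$, and assume that $N$ exceeds a large absolute constant. Consider a
layered family with
\begin{equation}\label{gap2}
M\le N,\qquad\beta_k\le N^{-4B}\alpha_{k+1}\quad(k<M).
\end{equation}
This time we take $\rho_k=N^{-B}\alpha_k^{1/2}$. The sum in \eqref{steps} is at most
$N^{1-B}$, so Lemma \ref{walk} applies.

\begin{lema}\label{stopped}
Let $0=\sigma_0\le\sigma_1\le\dots\le\sigma_n\le M$ be stopping times for
$(\mathcal F_k)$. Then
$$
\int\sum_{i=1}^n|F_{(\sigma_{i-1},\sigma_i]}(X)|^2\,d\mu\lesssim(\log N)\|F\|_2^2 .
$$
\end{lema}

\begin{proof}
Normalize $\|F\|_2=1$. For $0\le u<k\le M$, let $h_k^u$ be the indicator of the
event that $\sigma_{i-1}=u$ and $\sigma_i\ge k$ for some $i$. This function is
$\mathcal F_{k-1}$-measurable and nonincreasing in $k$, and $\sum_uh_k^u\le1$. The
integrand equals
$$
\sum_{u<k}h_k^u\,\big(|d_k|^2+2\re F_{(u,k-1]}\overline{d_k}\big)(X).
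$$
Put $\chi_k^u=(h_k^u)^\flat$. By Lemma \ref{walk}(c), it is enough to prove that
\begin{equation}\label{goal}
\sum_{u<k}|\langle\chi_k^uF_{(u,k-1]},d_k\rangle|\lesssim\Lambda .
\end{equation}

We compare the partial sums of $F$ with a martingale in an auxiliary time variable.
Set $\alpha_{M+1}=N^{4B}\beta_M$. For $0\le k\le M$, let $L_k$ be the power of $2$ in
$[N^2/\alpha_{k+1},2N^2/\alpha_{k+1})$. Denote by $\E$ the average over
$t\in[0,L_0)$, and by $\E_k$ the conditional expectation onto the dyadic intervals of
length $L_k$. Define the $L^2(\R^2)$-valued martingale $f_k=\E_k(U_tF)$, and let
$e_k=f_k-f_{k-1}$. Then $\sum_k\E\|e_k\|_2^2\le1$. Also
\begin{equation}\label{approx}
\|f_k(t)-U_tF_{[1,k]}\|_2\lesssim N^{-2}.
\end{equation}
Indeed, consider $e^{it(|\xi|^2-1)}$ on a time interval of length $L_k$. On the
first $k$ layers it varies by $O(\beta_kL_k)$, and on the other layers its mean is
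$O((\alpha_{k+1}L_k)^{-1})$.

Fix $u$, put $g_k=f_k-f_u$, and for $k>u$ define the operators
$$
T_k^u(t)=N^{-1}+U_t\chi_k^uU_{-t},\qquad P_k=\E_kT_k^u,\qquad Q_k=\E_{k-1}T_k^u .
$$
The averages are taken in the strong sense. The spectra of $P_k$ and $Q_k$ lie in
$[1/N,2]$, and $Q_k\le P_{k-1}$ for $k\ge u+2$. By Lemma \ref{comm},
$$
\|[P_k,Q_k]\|\le CL_{k-1}\rho_k^2\le2CN^{2-2B}\le N^{-B_0}.
$$
So Lemma \ref{calc} applies. Define $v_k,s_k\ge0$ by
$$
v_k^2=\E\|\mathcal A(P_k,Q_k)g_{k-1}\|_2^2,\qquad
s_k^2=\E\langle(P_k+Q_k)e_k,e_k\rangle+N^{-2}.
$$
Use $F_{(u,k-1]}\perp d_k$, the unitarity of $U_t$, \eqref{approx}, and
$\E_{k-1}e_k=0$. These give
\begin{align*}
\langle\chi_k^uF_{(u,k-1]},d_k\rangle
&=\E\langle T_k^ug_{k-1},e_k\rangle+O(N^{-2})\\
&=\E\langle(P_k-Q_k)g_{k-1},e_k\rangle+O(N^{-2}).
\end{align*}
Hence, by \eqref{calc2},
\begin{equation}\label{term}
|\langle\chi_k^uF_{(u,k-1]},d_k\rangle|\lesssim v_ks_k+s_k^2 .
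\end{equation}

To estimate the $v_k$, let $\Phi_k=\E\langle\Psi(P_k)g_k,g_k\rangle\ge0$ for $k>u$,
and $\Phi_u=0$. Expanding $g_k=g_{k-1}+e_k$ gives
\begin{align*}
\Phi_k={}&\E\langle\Psi(P_k)g_{k-1},g_{k-1}\rangle
+2\re\E\langle(\Psi(P_k)-\Psi(Q_k))g_{k-1},e_k\rangle\\
&+\E\langle\Psi(P_k)e_k,e_k\rangle .
\end{align*}
Since $\E_{k-1}(P_k-Q_k)=0$, formula \eqref{calc1} shows that the first term equals
$$
\E\langle\Psi(Q_k)g_{k-1},g_{k-1}\rangle-v_k^2+O(N^{-2})
\le\Phi_{k-1}-v_k^2+O(N^{-2}).
$$
Here we used the operator monotonicity of $\Psi$, or $g_u=0$ when $k=u+1$. The
second term is estimated by \eqref{calc2}, and the third is at most $\Lambda s_k^2$.
Therefore
$$
\Phi_k\le\Phi_{k-1}-v_k^2+C\Lambda(v_ks_k+s_k^2).
$$
Summing in $k$ and absorbing, we get
$\sum_kv_k^2\lesssim\Lambda^2\sum_ks_k^2$. By \eqref{term}, the terms of \eqref{goal}
with this value of $u$ add up to at most $C\Lambda\sum_ks_k^2$.

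It remains to sum over $u$. For each $k$ we have $\sum_{u<k}T_k^u\le2$. Hence the sum
of $s_k^2$ over all pairs $u<k$ is at most
$4\sum_k\E\|e_k\|_2^2+1\le5$. This proves \eqref{goal}.
\end{proof}

\begin{propo}\label{plac}
If a layered family satisfies \eqref{gap2} and $N$ is large, then
$$
\|F^*\|_{2,\infty}\lesssim(\log N)^{1/2}(\log\log N)\|F\|_2 .
$$
\end{propo}

\begin{proof}
Let $\ell=1+\log_2N$, and let $\mathcal K$ be the family of dyadic intervals of
integers $(j2^s,(j+1)2^s]$ contained in $[1,M]$. Then
$\sum_{K\in\mathcal K}\|F_K\|_2^2\le\ell\|F\|_2^2$. Every subinterval of $[1,M]$ is
a disjoint union of at most $2\ell$ members of $\mathcal K$.

For $K\in\mathcal K$ with right endpoint $m$, put $G_K=G[F_K,\beta_m]$ and
$\Gamma_K=G_K(x_m)$. Call $m$ \emph{marked} if it is the right endpoint of some $K$
with $\Gamma_K>\ell^{-4}$. This event belongs to $\mathcal F_m$. Consider the sets
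\begin{align*}
\Omega_1&=\Big\{\sum_{K\in\mathcal K}\Gamma_K>1\Big\},\\
\Omega_2&=\Omega_0\cap\bigcup_{K\in\mathcal K}
\{\Gamma_K\le\ell^{-4},\ |F_K(X)|>\ell^{-1}\}.
\end{align*}
Apply Lemma \ref{cordoba} with $w=1$. Part (b) gives
$\mu(\Omega_1)\lesssim\ell\|F\|_2^2$. Parts (a) and (c) give
$$
\mu(\Omega_2)\le\sum_K\ell^4\int_{\{G_K\le C\ell^{-4}\}}|F_K|^4
\lesssim\ell\|F\|_2^2 .
$$

Let $n$ be the power of $2$ in $[\ell^4,2\ell^4)$. Outside $\Omega_1$ there are at
most $n$ marked indices. Put $\tau_0=0$, and let $\tau_i$ be the $i$th marked index,
or $M$ if there is none. These are stopping times. Given $m\le M$, let $\tau$ be the
last marked index not exceeding $m$, or $0$ if there is none. No dyadic subinterval
of $(\tau,m]$ has a marked right endpoint. Hence, on
$\Omega_0\setminus(\Omega_1\cup\Omega_2)$,
$$
F^*(X)\le2+\max_{i\le n}|F_{(0,\tau_i]}(X)| .
$$
Apply \eqref{RM} to $u_i=F_{(\tau_{i-1},\tau_i]}(X)$. For each $s$, use Lemma
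\ref{stopped} with $\sigma_j=\tau_{j2^s}$. We obtain
$$
\int\max_{i\le n}|F_{(0,\tau_i]}(X)|^2d\mu\lesssim(\log n)^2\,\ell\,\|F\|_2^2 .
$$
By Lemma \ref{walk}(a), it follows that
$|\{F^*>3\}|\lesssim\ell(\log\ell)^2\|F\|_2^2$. Homogeneity completes the proof.
\end{proof}

\subsection*{Proof of Theorem \ref{tlac}}
We may assume that $N$ is large. Let $m=\lceil4B\log_2N\rceil$, and put
$\varepsilon_i=\delta_{im}$ for $1\le i\le N/m$. The radii $1\pm\varepsilon_i$ cut the
given radii into blocks of at most $m+1$ consecutive ones, and these blocks span
non-overlapping annuli. By \eqref{RM} and orthogonality, the maximal oscillation of
$S_Rf$ within the blocks has $L^2$ norm
$\lesssim(\log m)\|f\|_2\approx(\log\log N)\|f\|_2$.

It remains to treat the radii $1\pm\varepsilon_i$. We have
$\varepsilon_1\le1/100$ and $\varepsilon_{i+1}\le N^{-4B}\varepsilon_i$. Split the
nonzero differences $S_{1\pm\varepsilon_i}f-S_{1\pm\varepsilon_{i+1}}f$ according to
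the parity of $i$. Each class, listed in order of decreasing $i$, is a layered family
satisfying \eqref{gap2}. We conclude by Proposition \ref{plac}, as in the proof of
Theorem \ref{tdouble}. \qed

\section{Convergence and Bochner--Riesz means}\label{sec:conv}

\subsection*{Proof of Theorem \ref{tconv}}
For $k\ge16$, let $\kappa_k=1$ in case (a), and
$\kappa_k=(\log k)(\log\log k)^2$ in case (b). Suppose that $E$ has depth at most $m$
in $[a,b]\subset[2^k,2^{k+1}]$, with sequences of the appropriate kind. We claim
that, for $g\in L^2$ with spectrum in $\{a\le|\xi|\le b\}$ and for $\lambda>0$,
\begin{equation}\label{block}
\Big|\Big\{\sup_{R\in E\cap[a,b]}|S_Rg|>\lambda+C_m\|g\|_2\Big\}\Big|
\le C_m\kappa_k\lambda^{-2}\|g\|_2^2 .
\end{equation}
For $m=0$ this is Chebyshev's inequality.

For the inductive step, take $r$ and $\delta_j$ as in the definition of depth. We
first bound the supremum over the radii $a,b,r,r(1\pm\delta_j)$. In case (a) we use
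Theorem \ref{tdouble}. In case (b) we use Theorem \ref{tlac} for $j\le2k$. If $j>2k$,
the annulus between the radii $r$ and $r(1\pm\delta_j)$ has area $O(1)$, so that
$$
\|S_{r(1\pm\delta_j)}g-S_rg\|_\infty\lesssim\|g\|_2 .
$$
Next, let $(a_i,b_i)$ be the complementary intervals, and put
$g_i=S_{b_i}g-S_{a_i}g$. For $R\in[a_i,b_i]$ we have $S_Rg=S_{a_i}g+S_Rg_i$. Apply
the inductive hypothesis to each $g_i$, and use $\sum_i\|g_i\|_2^2\le\|g\|_2^2$.
This proves \eqref{block}.

Now let $f_k=S_{2^{k+1}}f-S_{2^k}f$. By assumption
$\sum_k\kappa_k\|f_k\|_2^2<\infty$. So \eqref{block} and the Borel--Cantelli lemma
show that
$$
\sup_{R\in E\cap[2^k,2^{k+1}]}|S_Rf-S_{2^k}f|\longrightarrow0
\qquad\text{almost everywhere}.
$$
Since $S_{2^k}f\to f$ almost everywhere \cite{CRV}, the theorem follows. \qed

\subsection*{Proof of Theorem \ref{tBR}}
On the unit disc put $u=-\log(1-|\xi|^2)$, so that $S^s$ has multiplier $e^{-su}$
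there. For $j\ge0$ let $R_j=(1-e^{-2^j})^{1/2}$. For $j\ge2$ the numbers
$\delta_j=1-R_j$ satisfy $\delta_j\le1/16$ and
$\delta_{j+1}\le4\delta_j^2\le\delta_j^{3/2}$. By Theorem \ref{tdouble}, the operator
$\sup_j|S_{R_j}f|$ is of weak type $(2,2)$.

For $2^{-j-1}\le s\le2^{-j}$, the multiplier $m_{j,s}$ of $S^s-S_{R_j}$ is supported
in the unit disc and satisfies
$$
|m_{j,s}|+s|\partial_sm_{j,s}|\lesssim\min(2^{-j}u,\,2^j/u).
$$
The squares of the right side have a bounded sum over $j$. The fundamental theorem of
calculus in $s$ and Plancherel's theorem therefore give
$$
\sum_{j\ge0}\Big\|\sup_{2^{-j-1}\le s\le2^{-j}}|S^sf-S_{R_j}f|\Big\|_2^2
\lesssim\|f\|_2^2 ,
$$
which finishes the proof. \qed

\begin{remark}
Theorems \ref{tdouble}--\ref{tconv} also hold for the circular partial sums
$\sum_{|n|<R}$ of double Fourier series, with the radii $r(1\pm\delta_j)$ and
uniformly in $r>0$. Indeed, fix a trigonometric polynomial $P$ and finitely many
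radii. Decreasing $r$ slightly, we may assume that none of the circles contains a
lattice point. If $\widehat\psi\in C_c^\infty$ and $\psi(0)=1$, then
$S_R(P\psi(\varepsilon\cdot))=\psi(\varepsilon\cdot)S_RP$ for small $\varepsilon$.
The maximal inequalities follow on letting $\varepsilon\to0$. In the proof of
\eqref{block}, the radii with $j>2k$ now produce only $O(1)$ different partial sums,
because $|n|^2$ is an integer.
\end{remark}

\end{document}
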